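\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\gh}{\mathfrak g}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ep}{\varepsilon}
\newcommand{\bB}{\beta_{\rm B}}

\title{A counterexample to Schramm's locality conjecture for random-cluster models, and a corrected statement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Schramm's locality conjecture for random-cluster models, proposed by Duminil-Copin and Tassion, is false for every $q>2$. It fails for periodic graphs, and also for uniformly non-amenable graphs of large girth. We then prove a corrected statement for the Potts model. Every sofic transitive graph has a thermodynamic critical point $\beta_*$ besides the usual one $\beta_c$. Along a convergent sequence of transient sofic graphs, the critical points accumulate between the values $\beta_c$ and $\beta_*$ of the limit. If the graphs of the sequence are amenable, their critical points converge to $\beta_*$, which we compute for regular trees. The infrared bound is replaced by a Ginibre-type inequality that needs no reflection symmetry.
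\end{abstract}

\section{Motivation}

Schramm's locality conjecture \cite{BNP11} says that the critical parameter of Bernoulli percolation on a transitive graph can be read off a large ball, unless the graph is one-dimensional. After several partial results \cite{BNP11,MT17,Hut20a,CMT23}, it was proved by Easo and Hutchcroft \cite{EH23}; see \cite{TN26} for site percolation. Duminil-Copin and Tassion \cite{DT17} conjectured the same for random-cluster models. They proved lower semi-continuity for $q\ge1$, and used the infrared bound to treat $\bbZ^r\times(\bbZ/2n\bbZ)^{d-r}$ for $r\ge3$ and integer $q\ge2$. They also asked whether the results for percolation on non-amenable graphs carry over.

There is a reason for caution. For $q>2$, the free and wired thresholds differ on a regular tree \cite{Hag96}. They agree on amenable graphs \cite{Jon99}, and the tree is a limit of such graphs, so they cannot both be local. We do not claim this remark as new. It does not tell which of the two fails, nor whether critical points converge at all. We show that the wired threshold, which is the one in the conjecture, is not local for any $q>2$. For Potts models, the free one is not local either, but along sequences of transient amenable graphs both converge to a third value. On the tree, this value is the transition point of finite regular graphs of large girth, found in \cite{DMSS14,HJP23,BBC23}.

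\section{About the failure of Schramm's conjecture}

\paragraph{Random-cluster model with a field}
Let $H=(V,E)$ be a finite graph, and let $H^*$ be obtained by joining every vertex to an extra vertex $\gh$, the ghost. Fix $q\ge1$, $\beta>0$ and $b\ge0$. Set $p=1-e^{-\beta}$ and $v=e^\beta-1$. Edges of $E$ have weight $v_e=v$ and ghost edges have weight $v_e=e^b-1$. The measure $\phi_{H,\beta,b}$ gives to a set $\omega$ of edges of $H^*$ the probability
\[
\frac1{Z_H(\beta,b)}\,q^{k(\omega)-1}\prod_{e\in\omega}v_e,
\]
where $k(\omega)$ is the number of clusters. Connections may go through $\gh$. We write $\phi[e]$ for the probability that $e$ is open, and set $f_H=\frac1{|V|}\log Z_H$. The FKG inequality and the usual comparisons in $\beta$, $b$ and boundary conditions \cite{Gri06} are used freely. A direct computation gives
\begin{equation}\label{eq:der}
\begin{gathered}
\partial_\beta\log Z_H=\tfrac1p\sum_{e\in E}\phi[e],\qquad
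\tfrac1p\phi[xy]=\tfrac1q+\tfrac{q-1}q\phi[x\lr y],\\
\partial_b\log Z_H=\sum_{x\in V}\big(\tfrac1q+\tfrac{q-1}q\phi[x\lr\gh]\big).
\end{gathered}
\end{equation}
So $f_H$ is convex in each variable, and $0\le f_H(\beta,b)-f_H(\beta,0)\le b$. By integration, for $\beta<\beta'$,
\begin{equation}\label{eq:int}
\int_\beta^{\beta'}\frac1{|V|}\sum_{e\in E}\frac{\phi_{H,t,b}[e]-\phi_{H,t,0}[e]}{1-e^{-t}}\,dt\le b,
\end{equation}
and every term of the sum is non-negative.

Below, $\bbG$ is an infinite, connected, transitive graph of finite degree $d$, with origin $0$ and balls $B_r$. Let $\phi_{\bbG,\beta}$ be the wired measure on $\bbG$ without field, and $\mathcal C$ the cluster of $0$. Set
\[
m_\bbG(\beta)=\phi_{\bbG,\beta}[|\mathcal C|=\infty],\qquad \beta_c(\bbG)=\inf\{\beta:m_\bbG(\beta)>0\}.
\]
For integer $q\ge2$, this is the critical inverse temperature of the Potts model (the normalization of \cite{DT17} differs by a factor $\frac{q-1}q$). For $\beta<\beta_c$, the free and wired measures agree and the radius of $\mathcal C$ has an exponential tail \cite{DRT19}. The same paper proves that
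\begin{equation}\label{eq:mf}
m_\bbG(\beta)\ge c\,(\beta-\beta_c(\bbG)).
\end{equation}
As observed in \cite{DT17}, the constant $c>0$ depends only on $q$, $d$ and a compact subset of $(0,\infty)$ containing $\beta$.

\paragraph{Local convergence and the counterexample}
We write $\bbG_n\to\bbG$ if, for every $R$, the rooted balls of radius $R$ are eventually isomorphic.

\begin{conjecture}[\cite{DT17}]
If $\bbG_n\to\bbG$ and $\beta_c(\bbG_n)<\infty$ for all $n$, then $\beta_c(\bbG_n)\to\beta_c(\bbG)$.
\end{conjecture}

Let $\iota(\bbG)=\inf|\partial F|/|F|$ be the Cheeger constant, where $F$ ranges over finite sets of vertices and $\partial F$ is the inner vertex boundary. The graph is amenable if $\iota(\bbG)=0$. Let $\bbT_d$ be the $d$-regular tree, and for $q>2$ and $d\ge3$ set
\[
\bB=\log\frac{q-2}{(q-1)^{1-2/d}-1}.
\]

\begin{theorem}\label{thm:counter}
Fix a real number $q>2$ and $d\ge3$. If $\bbG_n\to\bbT_d$ and $\iota(\bbG_n)\to0$, then
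\[
\liminf_{n\to\infty}\beta_c(\bbG_n)\ge\bB>\beta_c(\bbT_d).
\]
The conjecture therefore fails along a sequence of Cayley graphs of virtually abelian groups. For $d=4$, it also fails along a sequence of Cayley graphs converging to $\bbT_4$ whose spectral radii are bounded away from $1$.
\end{theorem}

The last sequence satisfies the hypotheses under which Benjamini, Nachmias and Peres \cite{BNP11} proved locality for $q=1$. Their theorem thus extends to no $q>2$, which gives a negative answer to Question~1 of \cite{DT17} in this range.

\paragraph{Free energy of a sofic graph}
Finite graphs $H_k$ with degrees at most $d$ \emph{approximate} $\bbG$ if, for every $R$, the proportion of vertices of $H_k$ whose ball of radius $R$ is isomorphic to $B_R$ tends to $1$. If such graphs exist, $\bbG$ is called \emph{sofic}. Amenable graphs, regular trees and Cayley graphs of residually finite groups are sofic, and so are limits of sofic graphs. Sofic graphs satisfy the mass-transport principle \cite{AL07}.

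We need the following tool. Its proof combines a sequential form of the perturb-and-maximize representation of partition functions (see \cite{HJ12}) with the Lov\'asz extension \cite{Lov83} and the projected subgradient method.

\begin{proposition}\label{prop:free}
Fix $q\ge1$, $d$, $\beta>0$, $b\ge0$ and $\ep>0$. There exist $R$ and a function $\Psi$ of rooted balls of radius $R$ such that every finite graph $H=(V,E)$ with degrees at most $d$ satisfies
\[
\Big|f_H(\beta,b)-\frac1{|V|}\sum_{x\in V}\Psi(B_R(x))\Big|\le\ep.
\]
\end{proposition}

\begin{proof}
Discard the ghost edges if $b=0$. Attach to each edge $e$ of $H^*$ independent variables $T_e$, uniform on $[0,1]$, and $L_e$, with $\bbP[L_e>t]=1/(1+e^t)$. Set $a_e=\log v_e+L_e$. Let $\mathcal F_e$ be generated by all the variables $T$ and by the $L_{e'}$ with $T_{e'}\le T_e$. A random vector $s=(s_e)$ with entries in $[0,1]$ is \emph{adapted} if each $s_e$ is $\mathcal F_e$-measurable.

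Let $\rho(\omega)=|V|+1-k(\omega)$. For real $x,y$, we have $\bbE[\max(x+L_e,y)]=\log(e^x+e^y)$. Backward induction in the order given by $T$ then yields
\[
\Phi^*:=\log Z_H-|V|\log q=\max_\omega\bbE[a\cdot\omega-\rho(\omega)\log q],
\]
where $\omega$ ranges over adapted $\{0,1\}$-valued vectors. Let $\omega^*$ be a maximizer. Extend $\rho$ by $\rho(s)=\int_0^1\rho(\{e:s_e>t\})dt$. Level sets of adapted vectors are adapted, so that
\begin{equation}\label{eq:relax}
\bbE[a\cdot s-\rho(s)\log q]\le\Phi^*\qquad\text{for every adapted }s.
\end{equation}

Given $s$, open the edges one at a time in decreasing order of $s_e$, breaking ties with $T$. The edges that merge two clusters form a forest of weight $\rho(s)$. Fix $\ell\ge1$, and call a cluster \emph{small} if it has at most $\ell$ vertices and does not contain $\gh$. Let $z(s)$ be the indicator of the edges that merge two clusters of which at least one is small. At most $|V|/\ell$ mergers involve no small cluster. Therefore
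\[
z(s)\cdot s\ge\rho(s)-|V|/\ell,\qquad z(s)\cdot\omega\le\rho(\omega)\quad\text{for every }\omega,
\]
the second inequality because $z(s)$ is a forest.

Fix $J\ge1$ and set $s^0=0$. Define $g^j_e=\bbE[a_e-z_e(s^j)\log q\mid\mathcal F_e]$, and let $s^{j+1}_e$ be the point of $[0,1]$ closest to $s^j_e+J^{-1/2}g_e^j$. The $s^j$ are adapted. By the last two displays,
\[
\bbE[g^j\cdot\omega^*]\ge\Phi^*,\qquad \bbE[g^j\cdot s^j]\le\Phi^*+|V|\log q/\ell.
\]
With $C=C(q,d,\beta,b)$, we have $\bbE|g^j|^2\le C|V|$, and hence
\[
\bbE|s^{j+1}-\omega^*|^2\le\bbE|s^j-\omega^*|^2+2J^{-1/2}\big(\bbE[g^j\cdot s^j]-\Phi^*\big)+C|V|/J.
\]
Summing over $j<J$, we find that $\frac1J\sum_{j<J}\sum_e\bbE[g^j_es^j_e]$ is within $C'|V|(\ell^{-1}+J^{-1/2})$ of $\Phi^*$.

The value $z_e(s)$ depends only on $s$ and $T$ within distance $\ell+1$ of $e$ in $H$. Conditioning on $\mathcal F_e$ integrates out some of the independent variables $L$, and does not increase the range of dependence. By induction, $\bbE[g^j_es^j_e]$ is determined by the ball of radius $(j+1)(\ell+2)$ around $e$. It remains to take $\ell$ and $J$ large, and to share the term of each edge among its endpoints in $V$.
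\end{proof}

It follows that for sofic $\bbG$ the limit $f_\bbG=\lim_kf_{H_k}$ exists and does not depend on the approximation. Moreover, $f_{\bbG_n}\to f_\bbG$ pointwise whenever the $\bbG_n$ are sofic and $\bbG_n\to\bbG$. We define the \emph{thermodynamic critical point}
\[
\beta_*(\bbG)=\inf\{\beta:\partial_b^+f_\bbG(\beta,0)>1/q\}.
\]
It marks the onset of spontaneous magnetization on finite graphs that look like $\bbG$.

\begin{lemma}\label{lem:folner}
If $\bbG_n\to\bbG$ and $\iota(\bbG_n)\to0$, then $\bbG$ is sofic and, for every $\beta>0$,
\begin{align}
\limsup_n\ \tfrac1{2p}\sum_{e\ni0}\phi_{\bbG_n,\beta}[e]&\le\partial_\beta^+f_\bbG(\beta,0),\label{eq:fol1}\\
\tfrac1q+\tfrac{q-1}q\limsup_n m_{\bbG_n}(\beta)&\le\partial_b^+f_\bbG(\beta,0).\label{eq:fol2}
\end{align}
In particular, $\beta_*(\bbG)\le\liminf_n\beta_c(\bbG_n)$.
\end{lemma}

\begin{proof}
Choose finite sets $F_n$ in $\bbG_n$ with $|\partial F_n|/|F_n|\to0$. The induced graphs $H_n$ approximate $\bbG$. Identifying $\partial F_n$ with $\gh$ changes $\log Z_{H_n}$ by at most $|\partial F_n|\log q$, so the wired free energies also converge to $f_\bbG$. At parameters $\beta'\ge\beta$ and $b\ge0$, these wired measures dominate $\phi_{\bbG_n,\beta}$. Integrate \eqref{eq:der} over $[\beta,\beta']$ or over $[0,b]$, and let $n\to\infty$. Letting then $\beta'\downarrow\beta$ or $b\downarrow0$ gives \eqref{eq:fol1} and \eqref{eq:fol2}. The last claim follows from \eqref{eq:fol2} and \eqref{eq:mf}.
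\end{proof}

\section{A corrected form of Schramm's conjecture}

\begin{theorem}\label{thm:main}
Fix an integer $q\ge2$, and let $\bbG_n$ be sofic transitive graphs converging to $\bbG$. Assume that the $\bbG_n$ are transient, or that $q$ is even and $\beta_c(\bbG_n)<\infty$ for all $n$. Then
\begin{equation}\label{eq:main}
\beta_c(\bbG)\le\liminf_{n\to\infty}\beta_c(\bbG_n)\le\limsup_{n\to\infty}\beta_c(\bbG_n)\le\beta_*(\bbG).
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] If $\iota(\bbG_n)\to0$, for instance if the $\bbG_n$ are amenable, then $\beta_c(\bbG_n)\to\beta_*(\bbG)$.
\item[(ii)] If $\bbG$ is amenable, then $\beta_*(\bbG)=\beta_c(\bbG)$, and so $\beta_c(\bbG_n)\to\beta_c(\bbG)$.
\item[(iii)] For $q\ge3$ and $d\ge3$, we have $\beta_*(\bbT_d)=\bB$.
\end{enumerate}
\end{theorem}

Thus the critical temperature of a transient amenable graph is determined, up to a small error, by a large ball, even when this ball is a tree. The conjecture only predicts the wrong value. At a limit of such graphs, both bounds in \eqref{eq:main} are attained, the first by the constant sequence. The conjecture holds at this limit, within the class considered, if and only if $\beta_c=\beta_*$. Item (ii) contains the main theorem of \cite{DT17}.

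Three restrictions remain. The cluster-weight is an integer, because we use spins. The graphs are sofic, because $\beta_*$ is defined through finite graphs. Finally, for odd $q$ we do not treat graphs of quadratic growth.

\begin{question}
Remove these three restrictions.
\end{question}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

We use the following result of Bencs, Borb\'enyi and Csikv\'ari \cite{BBC23}. For real $q>2$, the free energies of finite $d$-regular graphs with girth tending to infinity converge. The limit, which is $f_{\bbT_d}(\beta,0)$ in our notation, satisfies
\begin{equation}\label{eq:bethe}
f_{\bbT_d}(\beta,0)\ge\log q+\tfrac d2\log(1+v/q),\quad\text{with equality if and only if }\beta\le\bB.
\end{equation}

\paragraph{The tree}
Set $w=e^\beta$. By the usual recursion \cite{Hag96}, the wired measure on the ball $B_n$ of $\bbT_d$ connects $0$ to $\partial B_n$ with probability $(y_n^d-1)/(y_n^d+q-1)$, where
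\[
y_1=w,\qquad y_{n+1}=\frac{wy_n^{d-1}+q-1}{y_n^{d-1}+w+q-2}.
\]
This map is increasing and takes values below $w$. Its fixed points are the positive roots of
\[
P(y)=y^d-wy^{d-1}+(w+q-2)y-(q-1).
\]
Hence $m_{\bbT_d}(\beta)>0$ as soon as $P$ has a root larger than $1$.

Let $s=(q-1)^{1/d}>1$. At $\beta=\bB$ we have $w=(s^d-1)/(s^{d-2}-1)$, and substitution shows that $1$, $s$ and $s^2$ are roots of $P$. By Descartes' rule of signs, they are simple and there is no other positive root. The root $s^2$ therefore survives a small decrease of $w$, and $\beta_c(\bbT_d)<\bB$. Since $P(0)<0$, we also get $P'(1)=q-(d-2)v>0$. Consequently,
\begin{equation}\label{eq:sub}
\hat p:=\frac v{q+v}<\frac1{d-1}\qquad\text{for all }\beta\le\bB.
\end{equation}

\paragraph{The approximating graphs}
Fix $\beta<\bB$. By \eqref{eq:bethe}, $\partial_\beta^+f_{\bbT_d}(\beta,0)=d\hat p/(2p)$. So \eqref{eq:fol1} reads
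\[
\limsup_n\sum_{e\ni0}\big(\phi_{\bbG_n,\beta}[e]-\hat p\big)\le0.
\]
The measure $\phi_{\bbG_n,\beta}$ dominates Bernoulli percolation of parameter $\hat p$. In a monotone coupling, the two configurations thus agree on any fixed ball with probability tending to $1$. This percolation is subcritical on $\bbT_d$ by \eqref{eq:sub}, so $m_{\bbG_n}(\beta)\to0$. By \eqref{eq:mf}, $\liminf\beta_c(\bbG_n)\ge\beta$. This proves the inequalities of the theorem.

\paragraph{Examples}
The tree $\bbT_d$ is the Cayley graph of the free product $\Gamma$ of $d$ groups of order two. This group is virtually free and residually finite. It therefore has a decreasing sequence of free normal subgroups $K_n$, of finite index and with trivial intersection. The Cayley graphs of $\Gamma/[K_n,K_n]$ converge to $\bbT_d$. These groups are virtually abelian, of rank tending to infinity. For large $n$, the graphs are thus amenable and transient, and have $\beta_c<\infty$.

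For the second example, let $\mathbb F$ be the free group on $a,t$, and consider
\[
\mathbb F/N_k=\langle a,t\mid[a,t^iat^{-i}]=1,\ 1\le i\le k\rangle.
\]
The elements $a$ and $t^{k+1}at^{-k-1}$ generate a free subgroup of rank two, so the Cayley graph $\mathbb H_k$ is non-amenable. As $k\to\infty$, it converges to the Cayley graph of the amenable group $\bbZ\wr\bbZ$, and hence $\iota(\mathbb H_k)\to0$.

Let $K_n$ now be a decreasing sequence of finite-index normal subgroups of $\mathbb F$ with trivial intersection, and let $\bbG_{k,n}$ be the Cayley graph of $\mathbb F/(N_k\cap K_n)$. Its girth tends to infinity with $n$, uniformly in $k$. It is a finite cover of $\mathbb H_k$, so its Cheeger constant and its spectral radius are at most those of $\mathbb H_k$. Being non-amenable, it has $\beta_c<\infty$. Pick $\beta\in(\beta_c(\bbT_4),\bB)$. There must exist $k$ with $\liminf_n\beta_c(\bbG_{k,n})>\beta$, since otherwise a diagonal sequence would contradict the first part of the theorem. The sequence $(\bbG_{k,n})_n$ has the required properties.\hfill$\square$

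\section{Proof of Theorem~\ref{thm:main}}

From now on, $q\ge2$ is an integer. By \cite[Cor.~1.5]{TT21}, for each integer $D\ge1$ there is $C_D$ such that a transitive graph with $|B_r|\le r^{D+1}/C_D$ for some $r\ge C_D$ has growth $O(r^D)$. Graphs of growth $O(r^2)$ are recurrent, and graphs of linear growth have $\beta_c=\infty$. So, for a universal $c_0>0$, the graphs $\bbG_n$ of the theorem satisfy
\begin{equation}\label{eq:growth}
|B_r|\ge c_0r^3\text{ for all }r\ge1,\quad\text{or}\quad q\text{ is even and }|B_r|\ge c_0r^2\text{ for all }r\ge1.
\end{equation}
The theorem will follow from a bound on subcritical clusters which is uniform in the graph.

\begin{proposition}\label{prop:tight}
Fix $d$, $0<\beta_0<\beta_1<\infty$ and $\ep>0$. There exists $N$ such that $\phi_{\bbG,\beta_0}[|\mathcal C|\ge N]\le\ep$ for every sofic transitive graph $\bbG$ of degree $d$ satisfying \eqref{eq:growth} and $\beta_c(\bbG)\ge\beta_1$.
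\end{proposition}

Our main tool is a bound on the gradient of a ratio of magnetizations. It comes from Ginibre's duplication of variables \cite{Gin70}, and is a relative of the inequalities of Messager, Miracle-Sol\'e and Pfister \cite{MMP78} and of Lebowitz and Pfister \cite{LP81}.

On a finite graph $H=(V,E)$ with fields $b_x\ge0$, the Potts measure $\langle\cdot\rangle$ gives to $\sigma\in(\frac{2\pi}q\bbZ/2\pi\bbZ)^V$ a weight
\[
\exp\Big(\beta\sum_{xy\in E}\mathbf 1_{\sigma_x=\sigma_y}+\sum_xb_x\mathbf 1_{\sigma_x=0}\Big).
\]
Write $\sigma_{xy}=\sigma_x-\sigma_y$. By the Edwards--Sokal coupling, $\langle e^{ik\sigma_x}\rangle=\phi[x\lr\gh]$ and $\langle\cos k\sigma_{xy}\rangle=\phi[x\lr y]$ for $0<k<q$.

\begin{lemma}\label{lem:gin}
Let $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ have the same $\beta$ and fields $b_x\ge b'_x\ge0$. Set $m_x=\langle\cos\sigma_x\rangle$, $m'_x=\langle\cos\sigma_x\rangle'$ and $\Delta_{xy}=\langle\cos\sigma_{xy}\rangle-\langle\cos\sigma_{xy}\rangle'$. Then
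\[
|m_xm'_y-m_ym'_x|\le\sqrt{2\Delta_{xy}}.
\]
If $q$ is even, the left-hand side is also at most $\Delta_{xy}$.
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'$ be independent samples of the two measures. Write $\sigma_x=\alpha_x-\gamma_x$ and $\sigma'_x=\alpha_x+\gamma_x$, where $\alpha_x,\gamma_x\in\frac\pi q\bbZ/2\pi\bbZ$ are congruent modulo $2\pi/q$. This substitution is two-to-one at each site, and we choose the preimage uniformly. We have $\mathbf 1_{u=0}=\frac1q\sum_{k=0}^{q-1}\cos ku$ for $u\in\frac{2\pi}q\bbZ/2\pi\bbZ$, and
\begin{align*}
\cos k\sigma_{xy}+\cos k\sigma'_{xy}&=2\cos k\alpha_{xy}\cos k\gamma_{xy},\\
b_x\cos k\sigma_x+b'_x\cos k\sigma'_x&=(b_x+b'_x)\cos k\alpha_x\cos k\gamma_x+(b_x-b'_x)\sin k\alpha_x\sin k\gamma_x.
\end{align*}
These are positive semi-definite kernels in $(\alpha,\gamma)$, and so is the indicator of the congruence. Such kernels are stable under sums, products and exponentials. Hence $Q(F,G)=\bbE[F(\alpha)\overline{G(\gamma)}]$ is a positive semi-definite Hermitian form.

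Take $F(\alpha)=e^{i(\alpha_x+\alpha_y)}$ and $G(\alpha)=\sin\alpha_{xy}$. Then $Q(F,F)\le1$, and
\[
\cos\sigma_{xy}-\cos\sigma'_{xy}=2G(\alpha)G(\gamma),\qquad
e^{i(\sigma_x+\sigma'_y)}-e^{i(\sigma_y+\sigma'_x)}=-2iF(\alpha)G(\gamma).
\]
Thus $Q(G,G)=\Delta_{xy}/2$ and $|m_xm'_y-m_ym'_x|=2|Q(F,G)|$. The Cauchy--Schwarz inequality gives the first claim.

If $q=2k$, set $s_x=\cos k\sigma_x$ and $s'_x=\cos k\sigma'_x$, both in $\{\pm1\}$. With $G(\alpha)=\cos k\alpha_x\sin k\alpha_y$,
\[
\Delta_{xy}+m'_xm_y-m_xm'_y=\bbE[(s_x+s'_x)(s_y-s'_y)]=4Q(G,G)\ge0.
\]
Exchanging $x$ and $y$ gives the second claim.
\end{proof}

Fix $\bbG$ as in Proposition~\ref{prop:tight}. Constants $c,C>0$, and the meaning of ``small enough'', depend only on $q,d,\beta_0,\beta_1$. Set
\[
A(\beta,n)=\phi_{\bbG,\beta}\big[\min(1,|\mathcal C|/n)\big].
\]
We use the differential inequality of Hutchcroft \cite[Sec.~3]{Hut20b}. For every integer $k\ge1$ and $t\in[\beta_0,\beta_1]$, the lower right derivative satisfies
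\begin{equation}\label{eq:osss}
\frac{d}{dt}\log\phi_{\bbG,t}[|\mathcal C|\ge k]\ge\frac c{A(t,k)}-C.
\end{equation}
The next lemma is one step of a multi-scale argument in the spirit of \cite{EH23}. Its Step~3 plays the role of the two-arm estimates of \cite{AKN87,Hut20a}.

\begin{lemma}\label{lem:step}
Let $\eta$ be small enough, $n\ge\exp(\eta^{-11})$ and $\beta_0\le\beta<\beta_1-2\sqrt\eta$. If $A(\beta,n)\ge\eta$, then $A(\beta+2\sqrt\eta,\lceil n^{5/4}\rceil)\ge\eta$.
\end{lemma}

\begin{proof}
Set $b=1/n$, $\mu=\eta/(q+2)$, $r=\lceil\eta^{-10}\rceil$ and $S=B_{4n}$. We work with the free measures $\phi_{\Lambda,t,b}$ on a ball $\Lambda\supset S$, which will be taken large.

\medskip\noindent\emph{Step 1. The field produces a magnetization.}
Given the state of the edges of $\Lambda$, a cluster with $s$ vertices is joined to $\gh$ with probability
\[
\frac{e^{bs}-1}{e^{bs}-1+q}\ge\frac{\min(1,s/n)}{q+1}.
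\]
Moreover, $\phi_{\Lambda,t,b}$ dominates $\phi_{\Lambda,\beta,0}$ for $t\ge\beta$, and the latter converges to $\phi_{\bbG,\beta}$. So for large $\Lambda$,
\begin{equation}\label{eq:mu}
\phi_{\Lambda,t,b}[x\lr\gh]\ge\mu\qquad\text{for all }x\in S\text{ and }t\ge\beta.
\end{equation}

\noindent\emph{Step 2. Choice of the temperature.}
For an edge $e=xy$, set
\[
D_e^\Lambda(t)=\phi_{\Lambda,t,b}[x\lr y]-\phi_{\Lambda,t,0}[x\lr y]\ge0.
\]
Both terms increase with $\Lambda$. Hence $D_e^\Lambda(t)$ has a limit $D_e(t)$, which is invariant under automorphisms.

Apply \eqref{eq:int} on $[\beta,\beta+\eta]$ to graphs approximating $\bbG$. Around a vertex whose ball is isomorphic to $B_R$, bound the measure with field from below by the free measure on $B_R$, and the measure without field from above by the wired one. The free and wired measures without field have the same limit as $R\to\infty$, since $t<\beta_c(\bbG)$. Fatou's lemma and \eqref{eq:der} give
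\[
\frac{q-1}{2q}\int_\beta^{\beta+\eta}\sum_{e\ni0}D_e(t)\,dt\le b.
\]
By transitivity and dominated convergence, $\int_\beta^{\beta+\eta}\max_{e\subset S}D^\Lambda_e(t)\,dt\le5b$ for large $\Lambda$. We fix such a $\Lambda$, for which \eqref{eq:mu} also holds.

Let $\langle\cdot\rangle_{t,b}$ be the Potts measure on $\Lambda$, and set
\[
\kappa_e(t)=\langle\cos\sigma_{xy}\mid\sigma_0=0\rangle_{t,b}-\langle\cos\sigma_{xy}\rangle_{t,b}.
\]
Conditioning on $\sigma_0=0$ amounts to an infinite field at the origin. So $\kappa_e\ge0$, and
\[
\sum_e\kappa_e(t)=\tfrac q{q-1}\,\partial_t\log\langle\mathbf 1_{\sigma_0=0}\rangle_{t,b}.
\]
As $\langle\mathbf 1_{\sigma_0=0}\rangle_{t,b}\in[1/q,1]$, this sum has integral at most $2\log q$. By Markov's inequality, we can fix $t\in[\beta,\beta+\eta]$ such that, writing $D_e=D_e^\Lambda(t)$ and $\kappa_e=\kappa_e(t)$ from now on,
\begin{equation}\label{eq:good}
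\max_{e\subset S}D_e\le\frac C{n\eta},\qquad\sum_e\kappa_e\le\frac C\eta.
\end{equation}

\noindent\emph{Step 3. Order at short distance, without field.}
Set $\tau(x)=\phi_{\Lambda,t,0}[0\lr x]$. We claim that
\begin{equation}\label{eq:short}
\tau(x)\ge\mu^2/2\qquad\text{for all }x\in B_r.
\end{equation}
Let $\Gamma$ be a geodesic from $0$ to $x$, of length $\ell\le r$. Couple $\omega\subset\omega^+$ with laws $\phi_{\Lambda,t,0}$ and $\phi_{\Lambda,t,b}$. Let $\pi$ and $\pi^+$ be the partitions of the vertices of $\Gamma$ given by connections that use no edge of $\Gamma$. Then $\pi^+$ is coarser than $\pi$.

Under either measure, given that the partition is $\pi$, the edges of $\Gamma$ follow the random-cluster measure on $\Gamma$ with boundary condition $\pi$. They are all open with probability $qv^\ell/Z_\pi$, where $v=e^t-1$ and
\[
Z_\pi=\sum_{\xi\subset\Gamma}v^{|\xi|}q^{k(\xi\vee\pi)}\le q(q+v)^\ell.
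\]
If $\pi^+\ne\pi$, the term $\xi=\emptyset$ shows that $Z_{\pi^+}\le Z_\pi-1$. The conditional probability is then larger by at least $C^{-r}$. Therefore
\[
C^{-r}\,\bbP[\pi\ne\pi^+]\le\phi_{\Lambda,t,b}[\Gamma\text{ open}]-\phi_{\Lambda,t,0}[\Gamma\text{ open}]\le\sum_{e\in\Gamma}D_e.
\]
The conditional probability of $0\lr x$ is also the same function of the partition under both measures. With FKG, \eqref{eq:mu} and \eqref{eq:good}, we get
\[
\tau(x)\ge\phi_{\Lambda,t,b}[0\lr x]-\bbP[\pi\ne\pi^+]\ge\mu^2-C^{r+1}r/(n\eta).
\]
Since $\log n\ge\eta^{-11}$, this proves \eqref{eq:short}.

\medskip\noindent\emph{Step 4. Order at long distance.}
Apply Lemma~\ref{lem:gin} to $\langle\cdot\rangle_{t,b}$ and $\langle\cdot\rangle_{t,0}$, both conditioned on $\sigma_0=0$ (let a common field at the origin tend to infinity). Then $m'_x=\tau(x)$, we have $\mu\le m_x\le1$ on $S$, and $\Delta_{xy}=D_e+\kappa_e$ for $e=xy$. The function $u(x)=\tau(x)/m_x$ therefore satisfies
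\begin{equation}\label{eq:grad}
|u(x)-u(y)|\le\sqrt2\,\mu^{-2}\big(\sqrt{D_e}+\sqrt{\kappa_e}\big)\qquad\text{for }e=xy\subset S.
\end{equation}

We sum this bound along a random path. Let $r_j=2^jr$ and $X_0=0$. Given $X_j$, let $X_{j+1}$ be uniform in the ball of radius $r_j$ around $X_j$, and let $\Gamma_j$ be a uniform geodesic from $X_j$ to $X_{j+1}$. For $j\ge1$, the law of $X_j$ is bounded pointwise by $1/|B_{r_{j-1}}|$. By mass transport, if one such geodesic is started from every vertex, the expected number of them visiting a given vertex is at most $r_j+1$. So $p_j(e)=\bbP[e\in\Gamma_j]$ satisfies
\[
\max_ep_j(e)\le\frac{r_j+1}{|B_{r_{j-1}}|},\qquad\sum_ep_j(e)\le r_j.
\]

Assume first that the growth in \eqref{eq:growth} is cubic, so that $\sum_ep_j(e)^2\le C/r_j$. Choose $J$ with $n^{0.45}\le r_J<2n^{0.45}$. The path up to $X_{J+1}$ stays in $S$. By \eqref{eq:grad}, Cauchy--Schwarz and \eqref{eq:good},
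\[
\bbE|u(X_{J+1})-u(X_1)|\le\frac C{\mu^2}\sum_{j=1}^J\Big(\frac{r_j}{\sqrt{n\eta}}+\frac1{\sqrt{\eta r_j}}\Big)\le\frac C{\mu^2}\big(n^{-0.05}\eta^{-1/2}+\eta^{9/2}\big)\le\frac{\mu^2}4.
\]
If $q$ is even and we only have the quadratic bound in \eqref{eq:growth}, then $\max_ep_j(e)\le C/r_j$. We choose $n^{0.9}\le r_J<2n^{0.9}$ and use the second part of Lemma~\ref{lem:gin} instead:
\[
\bbE|u(X_{J+1})-u(X_1)|\le\frac C{\mu^2}\sum_{j=1}^J\Big(\frac{r_j}{n\eta}+\frac1{\eta r_j}\Big)\le\frac{\mu^2}4.
\]

In both cases $|B_{r_J}|\ge n^{4/3}$. By \eqref{eq:short}, $u(X_1)\ge\mu^2/2$. Hence $\bbE[\tau(X_{J+1})]\ge\mu\,\bbE[u(X_{J+1})]\ge\mu^3/4$. On the other hand, $X_{J+1}$ belongs to a given set $\mathcal C$ with probability at most $\min(1,|\mathcal C|/n^{4/3})$. By monotonicity,
\[
A(\beta+\eta,n^{4/3})\ge\mu^3/4\ge\eta^4.
\]

\noindent\emph{Step 5. Recovering the loss.}
Let $k=\lceil n^{5/4}\rceil$. As $k\le\eta^4n^{4/3}/2$, the last display gives $\phi_{\bbG,\beta+\eta}[|\mathcal C|\ge k]\ge\eta^4/2$. Suppose that $A(\beta+2\sqrt\eta,k)<\eta$. Integrating \eqref{eq:osss} over $[\beta+\sqrt\eta,\beta+2\sqrt\eta]$ yields
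\[
1\ge\tfrac12\eta^4\exp(c\eta^{-1/2}-C),
\]
which is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Set $\eta_j=1.02^{-j}\eta_0$. Choose $\eta_0\le\ep$ small enough for Lemma~\ref{lem:step}, and such that $\beta':=\beta_0+2\sum_j\sqrt{\eta_j}<\beta_1$. Let $N=n_0=\lceil\exp(\eta_0^{-11})\rceil$ and $n_{j+1}=\lceil n_j^{5/4}\rceil$. Since $1.02^{11}<5/4$, we have $n_j\ge\exp(\eta_j^{-11})$ for all $j$.

If $\phi_{\bbG,\beta_0}[|\mathcal C|\ge N]>\ep$, then $A(\beta_0,n_0)\ge\eta_0$. Iterating Lemma~\ref{lem:step} gives
\[
A(\beta',n_j)\ge\eta_j\ge(\log n_j)^{-1/11}\qquad\text{for all }j.
\]
But $\beta'<\beta_c(\bbG)$, so the radius of $\mathcal C$ has an exponential tail at $\beta'$. Since $|B_r|\le d^{r+1}$, the quantity $A(\beta',n)$ decays at least like a power of $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
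The first inequality in \eqref{eq:main} is \cite[Prop.~1]{DT17}. For the last one, take $0<\beta<\beta_0<\beta_1<\limsup\beta_c(\bbG_n)$. Pass to a subsequence along which $\beta_c(\bbG_n)\ge\beta_1$ and the degree is that of $\bbG$. Fix $\ep>0$, and let $N$ be given by Proposition~\ref{prop:tight}.

Let $b>0$ and let $H=(V,E)$ be a finite graph with degrees at most $d$. By \eqref{eq:int}, there is $t\in[\beta,\beta_0]$ for which a monotone coupling $\omega\subset\omega^+$ of $\phi_{H,t,0}$ and $\phi_{H,t,b}$ satisfies
\[
\bbE|\omega^+\setminus\omega|\le b|V|\big(1+\tfrac1{\beta_0-\beta}\big),
\]
ghost edges included. Suppose that $x\lr\gh$ in $\omega^+$. Then either the cluster $\mathcal C_x$ of $x$ in $\omega$ has at least $N$ vertices, or an edge of $\omega^+\setminus\omega$ has an endpoint within distance $N$ of $x$. By \eqref{eq:der} and monotonicity,
\[
\frac{f_H(\beta,b)-f_H(\beta,0)}b\le\frac1q+\frac1{|V|}\sum_x\phi_{H,\beta_0,0}[|\mathcal C_x|\ge N]+Kb,
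\]
where $K$ depends only on $d$, $N$ and $\beta_0-\beta$.

Let $H$ run through an approximation of $\bbG_n$. By comparison with wired boundary conditions, the limsup of the average on the right is at most $\phi_{\bbG_n,\beta_0}[|\mathcal C|\ge N]\le\ep$. Now let $n\to\infty$, using Proposition~\ref{prop:free}, then $b\downarrow0$ and $\ep\downarrow0$. We obtain $\partial_b^+f_\bbG(\beta,0)\le1/q$ for every $\beta<\limsup\beta_c(\bbG_n)$, which proves \eqref{eq:main}.

Item (i) follows from \eqref{eq:main} and Lemma~\ref{lem:folner}. If $\bbG$ is amenable, the same lemma applied to the constant sequence gives $\beta_*(\bbG)\le\beta_c(\bbG)$, and (ii) follows.

For (iii), take the amenable transient graphs $\bbG_n\to\bbT_d$ of Section~\ref{sec:counter}. By (i) and Theorem~\ref{thm:counter}, $\beta_*(\bbT_d)=\lim\beta_c(\bbG_n)\ge\bB$. Conversely, let $t\le\beta<\beta_*(\bbT_d)$. If the endpoints of an edge $e\ni0$ are connected without using $e$, then $|\mathcal C|$ is at least the girth of $\bbG_n$. By Proposition~\ref{prop:tight}, the probability of this tends to $0$. Hence $\phi_{\bbG_n,t}[e]\to(e^t-1)/(q+e^t-1)$. By \eqref{eq:der} and comparison with wired boundary conditions,
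\[
f_{\bbG_n}(\beta,0)\le\log q+\int_0^\beta\frac{\sum_{e\ni0}\phi_{\bbG_n,t}[e]}{2(1-e^{-t})}\,dt\ \longrightarrow\ \log q+\tfrac d2\log(1+v/q).
\]
So equality holds in \eqref{eq:bethe}, and $\beta\le\bB$.
\end{proof}

\section{Comparison with the free threshold}

One may try to save the conjecture by using free boundary conditions. On $\bbT_d$, the free measure is Bernoulli percolation of parameter $\hat p$, so by \eqref{eq:sub} its threshold is strictly larger than $\bB$. On amenable graphs, the free and wired thresholds coincide. Theorem~\ref{thm:main} thus shows that the free threshold is not local for any integer $q\ge3$.

For $d=3$, the wired, thermodynamic and free thresholds of the tree are, in the variable $v$,
\[
2\sqrt{q-1}\ <\ (q-1)^{1/3}+(q-1)^{2/3}\ <\ q,
\]
and the three expressions merge at $q=2$. For general $d$ and large $q$, they are of order $q^{1/(d-1)}$, $q^{2/d}$ and $q$. The wired tree orders too early because a positive fraction of each ball lies on its boundary. In a graph with small Cheeger constant, the ordered phase has to win on free energy alone. Two questions follow.

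\begin{question}
Is $\beta_c(\bbG)<\beta_*(\bbG)$ for every non-amenable sofic transitive graph and every $q>2$?
\end{question}

\begin{question}
Is every point of $[\beta_c(\bbT_d),\bB]$ the limit of $\beta_c(\bbG_n)$ for some sequence $\bbG_n\to\bbT_d$?
\end{question}

\end{document}
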